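\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Dimension drop for $p$-harmonic measure]{Dimension drop for $p$-harmonic measure on Ahlfors regular sets and Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

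\begin{abstract}
We ask when the measure associated with a nonnegative $p$-harmonic function vanishing on a set $E\subset\R^n$ has smaller Hausdorff dimension than $E$. For all $1<p<\infty$ and $n\ge2$ we find the exact threshold for Ahlfors $s$-regular sets of positive capacity: the dimension drops on every such set if and only if $s>n-1$. It also drops on uniformly non-flat sets when $s$ is near $n-1$, and on subsets of a hyperplane when $n-2+1/p\le s<n-1$.

We then prove the drop for corner Cantor sets in $\R^n$ and for self-similar Cantor sets on a line in the plane, including those of small dimension. This answers a question of Lewis for snowflakes and for these Cantor sets, and extends theorems of Azzam, Tolsa, Batakis, Makarov and Volberg from $p=2$ to every $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper compares the dimension of a $p$-harmonic measure with the dimension of the boundary on which it lives. We begin by defining the measure. Fix $n\ge2$ and $1<p<\infty$, and write $A(\eta)=|\eta|^{p-2}\eta$. A function is \emph{$p$-harmonic} if it is a continuous weak solution of $\nabla\cdot A(\nabla u)=0$. For a closed set $E$ and an open set $O$ in $\R^n$, let $\cP(E,O)$ be the class of continuous functions $u\ge0$ in $O$ which vanish on $E\cap O$ and are $p$-harmonic in $O\setminus E$. We allow $u$ to vanish on some components of $O\setminus E$. Each $u\in\cP(E,O)$ is a subsolution in $W^{1,p}_{\rm loc}(O)$, so there is a Radon measure $\mu_u$ in $O$, carried by $E$, with
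\begin{equation}\label{riesz}
\int\langle A(\nabla u),\nabla\phi\rangle\,dx=-\int\phi\,d\mu_u\qquad\text{for }\phi\in C_0^\infty(O);
\end{equation}
see \cite[Chapters 7 and 21]{HKM}. This is the \emph{$p$-harmonic measure} associated with $u$. When $p=2$ and $u$ is a Green function, it is harmonic measure $\omega$. We write $\dim$ for Hausdorff dimension, and $\dim\mu$ for the infimum of $\dim F$ over Borel sets $F$ carrying $\mu$. One speaks of \emph{dimension drop} when $\dim\mu_u<\dim E$.

A compact set $E$ of positive diameter is \emph{$(s,C_0)$-regular} if it is the support of a measure $\sigma$ such that
\begin{equation}\label{reg}
C_0^{-1}r^s\le\sigma(B(x,r))\le C_0r^s\qquad\text{for }x\in E,\ 0<r\le\diam E .
\end{equation}
Then $\sigma$ is comparable to Hausdorff measure $\cH^s|_E$, and $\dim E=s$. Self-similar sets with the open set condition are regular. Regular sets with $s\le n-p$ have zero $p$-capacity, so we always take
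\[
s>s_*:=\max(0,n-p).
\]
We call $E$ \emph{$\beta$-non-flat} if, for every $x\in E$, $0<r\le\diam E$ and hyperplane $P$,
\[
\sup_{y\in E\cap B(x,r)}d(y,P)+\sup_{y\in P\cap B(x,r)}d(y,E)\ge\beta r .
\]

For harmonic measure much is known. In the plane $\dim\omega\le1$, by the theorems of Makarov \cite{Mak} and Jones and Wolff \cite{JW}, so the dimension drops whenever $\dim E>1$. Cantor sets were first studied by Carleson \cite{Car}. The next result goes back to \cite{MV,Vol,Bat}; see also \cite{UZ}.

\begin{thmx}[Makarov--Volberg, Volberg, Batakis]\label{thmA}
In the plane, harmonic measure has dimension drop on four corner Cantor sets whose ratios stay in a compact subinterval of $(0,1/2)$, and on self-similar Cantor sets contained in a line.
\end{thmx}

Sets with no recursive structure were treated in \cite{Azz} and \cite{Tol}.

\begin{thmx}[Azzam, Tolsa]\label{thmB}
Let $\Omega\subset\R^n$ be a domain with $(s,C_0)$-regular boundary. Then $\dim\omega<s$ if $s>n-1$, if $\partial\Omega$ is $\beta$-non-flat and $s$ is close enough to $n-1$, or if $\partial\Omega$ lies in a hyperplane and $n-3/2\le s<n-1$.
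\end{thmx}

Regularity alone does not suffice. David, Jeznach and Julia \cite{DJJ} found planar regular sets of small dimension with $\omega$ comparable to $\cH^s$. Cai, Jeznach and Tolsa gave further examples, by a circular Cantor construction \cite{CJT1}, and on a line for every $0<s<1/2$ \cite{CJT2}.

The study of $\dim\mu_u$ for $p\ne2$ began with Bennewitz and Lewis \cite{BL}. They showed that on planar snowflakes $\dim\mu_u<1$ when $p>2$, while $\dim\mu_u>1$ when $p<2$. For $p\ge n$ there are the following bounds from \cite{ALV1,ALV2}.

\begin{thmx}[Akman, Lewis, Vogel]\label{thmC}
If $p>n$, or if $p=n$ and the boundary is uniformly fat, then $\mu_u$ is carried by a set of $\sigma$-finite $\cH^{n-1}$ measure. On the corner Cantor sets defined below, $\dim\mu_u<n-1$ when $p\ge n$.
\end{thmx}

Theorem \ref{thmC} gives a dimension drop when $p\ge n$ and $\dim E>n-1$. It says nothing when $p<n$ or when $\dim E$ is small. Among the open problems in \cite{Lew}, Lewis asked whether the dimension drops for every $1<p<\infty$ on snowflakes and on self-similar Cantor sets.

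Our first theorem decides for which $s$ the drop is forced by regularity.

\begin{theorem}\label{main}
Let $n\ge2$, $1<p<\infty$ and $s_*<s\le n$.
\begin{itemize}
\item[a)] If $s>n-1$, there is $\delta=\delta(n,p,s,C_0)>0$ such that $\dim\mu_u\le s-\delta$ whenever $E$ is $(s,C_0)$-regular and $u\in\cP(E,O)$.
\item[b)] If $s\le n-1$, there are an $s$-regular set $E\subset B(0,2)$ and $u\in\cP(E,B(0,4))$ such that $\mu_u$ is comparable to $\cH^s|_E$.
\end{itemize}
\end{theorem}

Part a) applies to either side of the von Koch snowflake. Under geometric assumptions the drop persists at and below the threshold.

\begin{theorem}\label{border}
Let $E$ be $(s,C_0)$-regular and let $u\in\cP(E,O)$.
\begin{itemize}
\item[a)] There is $\delta=\delta(n,p,C_0,\beta)>0$ such that $\dim\mu_u\le s-\delta$ if $E$ is $\beta$-non-flat and $s\ge n-1-\delta$.
\item[b)] If $E$ lies in a hyperplane and $n-2+1/p\le s<n-1$, then $\dim\mu_u\le s-\delta$ for some $\delta=\delta(n,p,s,C_0)>0$.
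\end{itemize}
\end{theorem}

We turn to Cantor sets. Let $0<a\le b<1/2$, let $a_k\in[a,b]$ for $k\ge1$, and put $\ell_0=1$, $\ell_k=a_1\cdots a_k$. Start from $[0,1]^n$, and at step $k$ replace each cube by its $2^n$ closed corner cubes of side $\ell_k$. The points that survive all steps form the \emph{corner Cantor set} $K$. The mass distribution principle gives
\begin{equation}\label{dimK}
\dim K=\liminf_{k\to\infty}\frac{nk\log2}{\log(1/\ell_k)}.
\end{equation}

\begin{theorem}\label{corner}
Let $n\ge2$, $1<p<\infty$, and suppose $2^na^{n-p}>1$. There is $\delta=\delta(n,p,a,b)>0$ such that $\dim\mu_u\le(1-\delta)\dim K$ for every corner Cantor set $K$ as above and every $u\in\cP(K,O)$.
\end{theorem}

The condition $2^na^{n-p}>1$ is automatic for $p\ge n$. If all ratios equal $a$, it says exactly that $K$ has positive $p$-capacity.

\begin{theorem}\label{line}
Let $n=2$ and $1<p<\infty$. Let $K\subset\R\times\{0\}$ be the attractor of contracting similarities $S_1,\dots,S_m$ of the line, where $m\ge2$ and the sets $S_iK$ are disjoint. If $\dim K>2-p$, then $\dim\mu_u<\dim K$ for every $u\in\cP(K,O)$.
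\end{theorem}

\begin{remark}
These theorems answer Lewis's question for snowflakes, for corner Cantor sets, and for self-similar Cantor sets on a line. We do not settle it for an arbitrary self-similar Cantor set of dimension less than $n-1$. Nor do we prove that $n-2+1/p$ is sharp in Theorem \ref{border}; for $p=n=2$ this is shown in \cite{CJT2}.
\end{remark}

Section \ref{prep} collects estimates and comparison lemmas. In section \ref{equi} we show that the absence of a drop produces a solution whose measure is exactly uniform. Theorems \ref{main}, \ref{border}, \ref{corner} and \ref{line} are proved in sections \ref{smain}, \ref{sborder}, \ref{scorner} and \ref{sline}.

The passage from uneven distribution of mass to a dimension bound is due to Bourgain \cite{Bou} and was adapted in \cite{Bat,Azz}. The use of compactness and of a touching ball follows \cite{Azz}, and comparison with a slit follows \cite{Tol}. Adjusting a Cantor set one generation at a time, to correct its measure, is the strategy of \cite{DJJ}. For $p\ne2$ we have no Markov property and cannot subtract solutions, and for $n\ge3$ neither the strong comparison principle nor unique continuation is known. Our substitutes are an energy identity (Lemma \ref{rigid}), the absence of critical points for monotone solutions (Lemma \ref{cone}), and a count of nodal domains (Lemma \ref{cauchy}).

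\section{Notation and Preparatory Lemmas}\label{prep}

We write $B(x,r)$ for an open ball and $d(x,E)$ for distance. If $B$ is a ball, $tB$ is the concentric ball with $t$ times the radius. The letter $c$ denotes a constant $\ge1$ which may change from line to line. It depends only on $n$, $p$ and the constants in the hypotheses in force, and $X\approx Y$ means $c^{-1}\le X/Y\le c$. Closed sets converge in the local Hausdorff (Kuratowski) sense. By mollification, \eqref{riesz} holds for continuous $\phi\in W^{1,p}$ with compact support in $O$. Also,
\begin{equation}\label{scale}
v(x)=\lambda u(x_0+rx)\quad\text{implies}\quad\mu_v(F)=\lambda^{p-1}r^{p-n}\mu_u(x_0+rF).
\end{equation}
Put $\kappa=(n-1)/(p-1)$. A primitive of $r^{-\kappa}$, evaluated at $r=|x-z|$, is $p$-harmonic for $x\ne z$. By \emph{radial comparison} we mean the comparison principle on an annulus with an affine function of such a primitive.

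The first lemma is standard; see \cite{HKM,Lew77,Lew83,Tk} for a) and b), and \cite{BI,Man} for c).

\begin{lemma}\label{standard}
Let $u,v$ be $p$-harmonic in a connected open set $D$.
\begin{itemize}
\item[a)] If $u\ge0$ and $B(x,2r)\subset D$, then $u\approx u(x)$ on $\bar B(x,r)$ and $|\nabla u(x)|\le cu(x)/r$. Gradients of $p$-harmonic functions are continuous, and converge locally uniformly when the functions do.
\item[b)] Where $\nabla u\ne0$, the function $u$ is real analytic and its directional derivatives solve the linear elliptic equation $\nabla\cdot(DA(\nabla u)\nabla\zeta)=0$. If $\nabla u\ne0$ in $D$, $u\le v$, and $u=v$ at one point, then $u\equiv v$.
\item[c)] If $n=2$ and $u$ is not constant, the zeros of $\nabla u$ are isolated in $D$. Consequently, for $n=2$, if $u=v$ on a nonempty open set then $u\equiv v$.
\end{itemize}
\end{lemma}

We say that $E$ is \emph{thick} in $O$, with constants $\gamma>s_*$ and $c_0$, if the Hausdorff content satisfies $\cH^\gamma_\infty(E\cap B(x,r))\ge r^\gamma/c_0$ whenever $x\in E$ and $B(x,r)\subset O$. By the mass distribution principle, regular sets are thick up to the scale of their diameter. So are the sets of Theorem \ref{corner}, with $\gamma=n\log2/\log(1/a)$. Thickness implies uniform $p$-fatness. Hence there is $\tau=\tau(n,p,\gamma,c_0)>0$ such that for these $x,r$ and $u\in\cP(E,O)$,
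\begin{equation}\label{holder}
\sup_{B(x,t)}u\le c\,(t/r)^\tau\sup_{B(x,r)}u,\qquad 0<t<r;
\end{equation}
see \cite[Chapters 2 and 6]{HKM}.

\begin{lemma}\label{compact}
Let $E_j$ be thick in $O$ with fixed constants, and let $u_j\in\cP(E_j,O)$ be locally uniformly bounded. Along a subsequence, $E_j\to E$, $u_j\to u\in\cP(E,O)$ locally uniformly, and $\mu_{u_j}\to\mu_u$ weakly in $O$.
\end{lemma}

\begin{proof}
Equicontinuity follows from \eqref{holder} and Lemma \ref{standard} a). This gives the subsequence and $u\in\cP(E,O)$. By Caccioppoli's inequality, $\nabla u_j$ is locally bounded in $L^p$, so the $\mu_{u_j}$ are locally bounded. Fix $0\le\phi\in C_0^\infty(O)$ and test \eqref{riesz} for $u_j$ and $u_k$ with $\phi(u_j-u_k)$. We get
\[
\int\phi\,\langle A(\nabla u_j)-A(\nabla u_k),\nabla u_j-\nabla u_k\rangle\,dx\to0\quad\text{as }j,k\to\infty.
\]
So $\nabla u_j\to\nabla u$ in $L^p_{\rm loc}$, and we may pass to the limit in \eqref{riesz}.
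\end{proof}

Estimates of the next type go back to \cite{EL,KZ}; see also \cite[Section 2]{ALV2}. We give a short proof.

\begin{lemma}\label{supmu}
Let $u\in\cP(E,O)$, $x\in E$ and $B(x,4r)\subset O$. Then
\[
r^{p-n}\mu_u(B(x,r/2))\le c\sup_{B(x,r)}u^{p-1}.
\]
If $E$ is thick in $O$, then also $\sup_{B(x,r)}u^{p-1}\le c\,r^{p-n}\mu_u(B(x,2r))$.
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{riesz} and the inequalities of H\"older and Caccioppoli. For the second, take $x=0$, $r=1$, and assume $M=\sup_{B(0,1)}u>0$. Let $y$ maximize $(2-|y|)^qu(y)$ on $\bar B(0,2)$, where $q=q(n,p)$ is large, and put $t=2-|y|$. Then $u(y)\ge Mt^{-q}$, and $u\le2^qu(y)$ on $B(y,t/2)$.

The set $E$ must meet $B(y,t/4)$. Otherwise $|y|\ge t/4$, and the point $y'=y-ty/(8|y|)$ satisfies $u(y')\ge u(y)/c$ and $2-|y'|=9t/8$. For large $q$ this contradicts the choice of $y$.

Thus $v(z)=u(y+tz/2)/u(y)$ is at most $2^q$ in $B(0,1)$, equals $1$ at $0$, and has a zero in $B(0,1/2)$. It follows that $\mu_v(B(0,1))\ge1/c$. If not, Lemma \ref{compact} would give a nonnegative $p$-harmonic function in $B(0,1)$ taking both values $0$ and $1$. By \eqref{scale},
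\[
c\,\mu_u(B(0,2))\ge M^{p-1}t^{\,n-p-q(p-1)} .
\]
The exponent is negative for large $q$, and $t\le2$, so the lemma follows.
\end{proof}

\begin{lemma}\label{order}
If $u,v\in\cP(E,O)$ and $v\le u$, then $\mu_v\le\mu_u$.
\end{lemma}

\begin{proof}
Let $0\le\phi\in C_0^\infty(O)$ and $\psi_\ep=(1-(u-v)/\ep)^+$, so that $\psi_\ep=1$ on $E$. Testing with $\phi\psi_\ep$ and using the monotonicity of $A$, we obtain
\[
\int\phi\,d(\mu_u-\mu_v)\ge-\int\psi_\ep\langle A(\nabla u)-A(\nabla v),\nabla\phi\rangle\,dx .
\]
The right side tends to $0$ with $\ep$, because $\nabla u=\nabla v$ almost everywhere on $\{u=v\}$.
\end{proof}

For a compact piece of the boundary we can identify the case of equality.

\begin{lemma}\label{rigid}
Let $F\subset O$ be compact, and let $u,v\in\cP(F,O)$ be positive in $O\setminus F$. If $v\le u$ and $\mu_v(F)=\mu_u(F)$, then $u=v$ in a neighborhood of $F$.
\end{lemma}

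\begin{proof}
Take an open set $W$ with $F\subset W\Subset O$, and $0<t<\min_{\partial W}v$. The functions $U=(t-u)^+$ and $V=(t-v)^+$, restricted to $W$, have compact support in $W$. Testing with them gives
\[
\int_W|\nabla U|^p\,dx=t\mu_u(F)=t\mu_v(F)=\int_W|\nabla V|^p\,dx .
\]
The difference $U-V$ vanishes on $F$ and on $\{v\ge t\}$. Using it in \eqref{riesz} for $v$, we find $\int_W\langle A(\nabla V),\nabla U-\nabla V\rangle\,dx=0$. Therefore
\[
\int_W\Big(|\nabla U|^p-|\nabla V|^p-p\langle A(\nabla V),\nabla U-\nabla V\rangle\Big)\,dx=0 .
\]
Since $|\eta|^p$ is strictly convex, $U=V$. Hence $u=v$ on $W\cap\{v<t\}$.
\end{proof}

The last lemma is related to the lower gradient bounds in \cite{Lew77,LN}.

\begin{lemma}\label{cone}
Let $g$ be $p$-harmonic in a ball, and suppose $\partial_eg\ge\ep|\nabla g|$ there, for a unit vector $e$ and some $\ep>0$. Then $\nabla g$ vanishes everywhere or nowhere in the ball.
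\end{lemma}

\begin{proof}
For every $p$-harmonic $g$ and $1<p<\infty$, the field $X=A(\nabla g)$ belongs to $W^{1,2}_{\rm loc}$ \cite[Theorem 2.1]{CM}. Here $X$ takes values in the convex cone $\langle X,e\rangle\ge\ep|X|$. On this cone
\[
\zeta:=(\partial_eg)^{p-1}=\langle X,e\rangle^{p-1}|X|^{2-p}
\]
is a Lipschitz function of $X$, so $\zeta\in W^{1,2}_{\rm loc}$. Where $\nabla g\ne0$ we have
\[
\partial_eX=\mathfrak a\nabla\zeta,\qquad\mathfrak a=\frac{DA(\nabla g)}{(p-1)(\partial_eg)^{p-2}},
\]
and $\mathfrak a$ is bounded and uniformly elliptic. On $\{\nabla g=0\}$ both $\partial_eX$ and $\nabla\zeta$ vanish almost everywhere, and we let $\mathfrak a$ be the identity there. As $\partial_eX$ is divergence free, $\zeta$ is a continuous nonnegative weak solution of $\nabla\cdot(\mathfrak a\nabla\zeta)=0$. Moser's Harnack inequality finishes the proof.
\end{proof}

\section{Equidistribution and Balanced Pairs}\label{equi}

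Let $\cD_0=\{Q_0\},\cD_1,\dots$ be finite Borel partitions of a set $Q_0$, each refining the previous one. Let $\mu,\sigma$ be finite measures on $Q_0$, with $\sigma$ positive on every cell. For an integer $N\ge2$, call $Q\in\cD_k$ \emph{$N$-uniform} if $\mu(Q)>0$ and
\begin{equation}\label{unif}
\sum_{Q'\in\cD_{k+N},\ Q'\subset Q}\left|\frac{\mu(Q')}{\mu(Q)}-\frac{\sigma(Q')}{\sigma(Q)}\right|\le(8/N)^{1/2}.
\end{equation}
We use Bourgain's argument \cite{Bou} in the following form.

\begin{lemma}\label{bourgain}
Suppose no cell is $N$-uniform, and put $\theta=1-1/N$. Then there are families $\cG_k\subset\cD_{Nk}$ with $\sum_{Q\in\cG_k}\sigma(Q)\le\theta^k\mu(Q_0)$, such that $\mu$-almost every point lies in a member of $\cG_k$ for all large $k$.
\end{lemma}

\begin{proof}
For probability vectors $(x_i),(y_i)$, the Schwarz inequality gives $(\sum|x_i-y_i|)^2\le8(1-\sum\sqrt{x_iy_i})$. So for each $Q$, summing as in \eqref{unif},
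\[
\sum_{Q'}\sqrt{\mu(Q')\sigma(Q')}\le\theta\sqrt{\mu(Q)\sigma(Q)} .
\]
Let $\cG_k$ consist of those $Q\in\cD_{Nk}$ with $\sigma(Q)\le\theta^k\mu(Q)$. The other cells of $\cD_{Nk}$ have total $\mu$ measure at most
\[
\theta^{-k/2}\sum_{Q\in\cD_{Nk}}\sqrt{\mu(Q)\sigma(Q)}\le\theta^{k/2}\sqrt{\mu(Q_0)\sigma(Q_0)} .
\]
Now apply the Borel--Cantelli lemma.
\end{proof}

Suppose that, for some $L>1$, the cells of $\cD_k$ have diameter at most $CL^{-k}$ and $\sigma$ measure at least $L^{-ks}/C$. Using $\cG_k$ as a cover, we see that for large $N$,
\begin{equation}\label{drop}
\text{if no cell is $N$-uniform, then}\quad\dim\mu\le s-\frac{\log(1/\theta)}{N\log L}.
\end{equation}

Call $(E,u)$ an \emph{$(s,C_0)$-balanced pair} if $E\ne\emptyset$, $u\in\cP(E,\R^n)$, and $\sigma=\mu_u$ satisfies \eqref{reg} for all $x\in E$ and all $r>0$. Put
\begin{equation}\label{alpha}
\alpha=\frac{s-n+p}{p-1}=1-\kappa+\frac{s}{p-1}.
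\end{equation}
By Lemma \ref{supmu}, a balanced pair with $s>s_*$ satisfies
\begin{equation}\label{growth}
\sup_{B(x,r)}u\approx r^\alpha\quad(x\in E,\ r>0),\qquad u\le c\,d(\cdot,E)^\alpha .
\end{equation}
Balanced pairs are preserved by rotations and by $u\mapsto r^{-\alpha}u(x+r\,\cdot)$. By \eqref{growth} and Lemma \ref{compact}, a sequence of $(s,C_0)$-balanced pairs with $d(0,E_j)$ bounded has a subsequence converging to such a pair.

\begin{proposition}\label{limit}
Let $E_j$ be $(s_j,C_0)$-regular and $u_j\in\cP(E_j,O_j)$. Suppose that $s_j\to s>s_*$ and $\dim\mu_{u_j}\to s$. Then there is an $(s,C_0)$-balanced pair $(E,u)$ such that $E$ is a limit of translated and dilated copies of a subsequence of the $E_j$.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.1]{KRS}, $E_j$ has nested Borel partitions in which each cell $Q$ of generation $k$ satisfies
\[
E_j\cap B(x_Q,8^{-k}/4)\subset Q\subset B(x_Q,2\cdot8^{-k})
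\]
for some $x_Q\in E_j$. The set $E_j\cap O_j$ is a countable union of cells with $B(x_Q,4\cdot8^{-k})\subset O_j$ and $4\cdot8^{-k}\le\diam E_j$. Apply \eqref{drop} in each of them, with the measure $\sigma_j$ of \eqref{reg}. Since $s_j-\dim\mu_{u_j}\to0$, for large $j$ one of them contains an $N_j$-uniform cell $Q_j$, where $N_j\to\infty$.

Translate and dilate so that the inner ball of $Q_j$ becomes $B(0,1)$. Rescale $\sigma_j$ so that \eqref{reg} is preserved, and multiply $u_j$ by a constant so that $\mu_{u_j}(Q_j)=\sigma_j(Q_j)\le c$. By \eqref{unif}, $\mu_{u_j}-\sigma_j\to0$ weakly in $B(0,1)$. By Lemma \ref{supmu}, $u_j\le c$ in $B(0,1/4)$. Lemma \ref{compact} now gives a limit set $E'\ni0$ and $u'\in\cP(E',B(0,1/4))$ whose measure is the weak limit of the $\sigma_j$ there. So $\mu_{u'}$ satisfies \eqref{reg} for balls centered on $E'$ and contained in $B(0,1/4)$.

By the same two lemmas, $r^{-\alpha}u'(r\,\cdot)$ converges to a balanced pair along some sequence $r\to0$. A diagonal argument gives the assertion about $E$.
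\end{proof}

\section{Proof of Theorem \ref{main}}\label{smain}

\subsection{The case $s>n-1$}\label{above}
If a) fails, Proposition \ref{limit} gives a balanced pair with $s>n-1$, that is, with $\alpha>1$. We show that no such pair exists. Choose $y$ with $u(y)>0$, and let $x\in E$ be nearest to $y$. Then $u>0$ in $B(y,|x-y|)$. Radial comparison gives $u(x+t(y-x))\ge\ep t$ for some $\ep>0$ and all small $t>0$. This contradicts \eqref{growth}, and a) is proved.

\subsection{The case $s\le n-1$}
For $s=n-1$ take the unit sphere and a radial function. For $s<n-1$ we repeatedly replace a ball by many small balls centered on its boundary. The next lemma describes one replacement. Its constant does not depend on the number of small balls.

\begin{lemma}\label{cage}
There is $c_1=c_1(n,p)$ with the following property. Let $0<16\rho\le\delta\le1/10$, and assume that
\[
T:=\int_\rho^{\delta/4}(\delta/t)^\kappa\,dt\le1 .
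\]
Let $Z$ be a maximal $\delta$-separated subset of $\partial B(0,1)$, and $F=\bigcup_{z\in Z}\bar B(z,\rho)$. If $u\in\cP(F,B(0,4))$ and $M=\max_{\partial B(0,2)}u$, then
\begin{gather}
u\le c_1M(\delta+T)\quad\text{on }\bar B(0,1),\label{cage1}\\
c_1^{-1}M\delta^\kappa\rho^{1-\kappa}\le\max_{\partial B(z,2\rho)}u\le c_1M\delta^\kappa\rho^{1-\kappa}\quad\text{for }z\in Z.\label{cage2}
\end{gather}
\end{lemma}

\begin{proof}
Let $F'=\bigcup_{z\in Z}\bar B(z,\delta/4)$, and let $w\in\cP(F',B(0,2))$ have boundary value $1$ on $\partial B(0,2)$. Since $w$ is a subsolution, $m=\max_{\bar B(0,1)}w$ is attained on the unit sphere, and radial comparison gives $w\le m+c(|x|-1)^+$. Radial comparison on $\delta/4<|x-z|<2\delta$ then gives
\[
w\le\vartheta(m+c\delta)\quad\text{on }\bar B(z,\delta),\qquad\vartheta=\vartheta(n,p)<1 .
\]
These balls cover the sphere, so $m\le c\delta$.

On the other hand, radial comparison on $1+\delta/4<|x|<2$ gives $w((1+\delta/2)z)\ge\delta/c$. The annulus $\delta/4<|x-z|<3\delta/4$ misses $F'$, so $w\approx\delta$ on $\partial B(z,\delta/2)$ by Harnack's inequality. Put $\varphi(r)=\int_\rho^r(\delta/t)^\kappa dt$. One more radial comparison gives $c_2=c_2(n,p)$ with
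\begin{equation}\label{kink}
c_2^{-1}w(x)\le\varphi(|x-z|)-T\le c_2w(x)\qquad\text{for }\delta/4\le|x-z|\le\delta/2 .
\end{equation}

Define $w_\pm=T+c_2^{\pm1}w$ outside $F'$, and $w_\pm(x)=\varphi(|x-z|)$ for $\rho\le|x-z|\le\delta/4$. These functions are continuous. By \eqref{kink} and the pasting lemma \cite[Chapter 7]{HKM}, $w_+$ is a subsolution and $w_-$ is a supersolution in $B(0,2)\setminus F$. Both vanish on $\partial F$. On $\partial B(0,2)$ we have $w_\pm\approx1$ and $u\approx M$. Hence $c^{-1}Mw_+\le u\le cMw_-$. Since $w_-\le T+c\delta$ on $\bar B(0,1)\setminus F$ and $\varphi(2\rho)\approx\delta^\kappa\rho^{1-\kappa}$, the lemma follows.
\end{proof}

Now let $s_*<s<n-1$, so that $0<\alpha<1$. Put $\Lambda=2c_1$, and let $\rho=\rho(n,p,s)$ be small. We construct finite families $\mathcal B_k$ of balls of radius $\rho^k$, such that the balls $4B$, $B\in\mathcal B_k$, are disjoint subsets of $B(0,4)$. Let $E_k$ be the union of the closures of the balls in $\mathcal B_k$. Let $u_k\in\cP(E_k,B(0,4))$ have a fixed positive constant value on $\partial B(0,4)$. We will arrange that
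\begin{equation}\label{induct}
\Lambda^{-1}\rho^{k\alpha}\le M_B:=\max_{\partial(2B)}u_k\le\Lambda\rho^{k\alpha}\qquad\text{for }B\in\mathcal B_k .
\end{equation}
Start with $\mathcal B_0=\{B(0,1)\}$, and choose the boundary constant so that $M_{B(0,1)}=1$.

Suppose $\mathcal B_k$ has been built. For $B=B(x,\rho^k)\in\mathcal B_k$ define $\delta_B$ by
\begin{equation}\label{feedback}
M_B\,\delta_B^\kappa\,\rho^{1-\kappa}=\rho^{(k+1)\alpha}.
\end{equation}
By \eqref{alpha} and \eqref{induct}, $\delta_B\approx\rho^{s/(n-1)}$. So $\delta_B$ and $\rho/\delta_B$ tend to $0$ with $\rho$, uniformly in $k$ and $B$. The same is true of the corresponding number $T_B$ in Lemma \ref{cage}, because
\[
T_B\le\max(\delta_B,\delta_B^\kappa\rho^{1-\kappa})\log(1/\rho)\le\max(\delta_B,\Lambda\rho^\alpha)\log(1/\rho).
\]
Form $\mathcal B_{k+1}$ by replacing each $B$ with the balls $B(x+\rho^kz,\rho^{k+1})$, where $z$ runs through a maximal $\delta_B$-separated subset of the unit sphere. For small $\rho$ their fourfold enlargements are disjoint and lie in $\frac54B$.

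We claim that
\begin{equation}\label{step}
|u_{k+1}-u_k|\le\ep\rho^{k\alpha},
\end{equation}
where $\ep$ is independent of $k$ and tends to $0$ with $\rho$. First, by the comparison principle and radial comparison in $2B\setminus\bar B$,
\[
u_k-u_{k+1}\le\max_{E_{k+1}}u_k\le c\rho\,\Lambda\rho^{k\alpha}.
\]
Next put $\eta=\max_{E_k}u_{k+1}$, so that $u_{k+1}\le u_k+\eta$. Applying \eqref{cage1} in each $4B$ gives
\[
\eta\le c_1(\Lambda\rho^{k\alpha}+\eta)\max_B(\delta_B+T_B).
\]
For small $\rho$ we can absorb $\eta$ on the left, and \eqref{step} follows. In particular $\max_{\partial(2B)}u_{k+1}$ lies between $M_B/2$ and $2M_B$. Then \eqref{cage2} and \eqref{feedback} give \eqref{induct} for $k+1$, which completes the induction.

By \eqref{step}, $u_k$ converges uniformly to a function $u$, and $|u-u_k|\le2\ep\rho^{k\alpha}$ if $\rho$ is small. Let
\[
E=\bigcap_k\bigcup_{B\in\mathcal B_k}\overline{\tfrac54B}.
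\]
For $B\in\mathcal B_k$ we have $u\le2\Lambda\rho^{k\alpha}$ on $2B$. Hence $u\in\cP(E,B(0,4))$, and the first part of Lemma \ref{supmu} gives $\mu_u(B(x,r))\le Cr^s$ for $x\in E$, where $C=C(n,p,s)$.

For the lower bound, note that $4B\setminus\overline{\frac54B}$ misses $E$. By \eqref{induct} and Harnack's inequality, $u>t:=\rho^{k\alpha}/c$ on $\partial(2B)$, with $c=c(n,p)$. For small $\rho$ we also have $u\le2\ep\rho^{k\alpha}\le t/2$ on $B$. Testing with $(t-u)^+$ in $2B$ and using Poincar\'e's inequality,
\[
t\,\mu_u(2B)=\int_{2B}|\nabla(t-u)^+|^p\,dx\ge c^{-1}t^p\rho^{k(n-p)} .
\]
Thus $\mu_u(2B)\ge\rho^{ks}/c$, and so $\mu_u(B(x,r))\ge r^s/C$ for $x\in E$ and $r\le\diam E$. Therefore $\mu_u$ satisfies \eqref{reg}. This proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{border}}\label{sborder}

\subsection{Non-flat sets}
Suppose a) fails for $\delta=1/j$ and all large $j$. Proposition \ref{limit} gives a balanced pair $(E,u)$ with $s\ge n-1$, and $s=n-1$ by section \ref{above}. So $\alpha=1$. By \eqref{growth} and Lemma \ref{standard} a), the number $L=\sup_{\R^n\setminus E}|\nabla u|$ is finite and positive.

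Choose $y_j\notin E$ with $|\nabla u(y_j)|\to L$, and rescale so that $y_j=0$ and $d(y_j,E)=1$. In the limit we get a balanced pair, again called $(E,u)$, with $0\notin E$, $|\nabla u|\le L$ off $E$, and $\nabla u(0)=Le$ for a unit vector $e$. The new set $E$ is still a limit of rescaled $\beta$-non-flat sets, so it is $\beta/2$-non-flat at all scales.

Let $D$ be the component of $\R^n\setminus E$ containing $0$. By Lemma \ref{standard} b) and the strong maximum principle for $\partial_eu$, the set $\{\nabla u=Le\}$ is open and closed in $D$. So $u$ is affine in $D$. As $u>0$ in $D$ and $u=0$ on $\partial D$, the set $D$ is a half space. Hence $E$ contains a hyperplane $P$.

The restriction of $\mu_u$ to $E\setminus P$ has zero $(n-1)$-density at $\cH^{n-1}$-almost every $x\in P$ \cite[Chapter 2]{Mat}. At such a point the lower bound in \eqref{reg} forces $\sup_{y\in E\cap B(x,r)}d(y,P)=o(r)$. This contradicts non-flatness.

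\subsection{Subsets of a hyperplane}
Suppose b) fails. We get a balanced pair with $E\subset P=\{x_n=0\}$ and
\[
\lambda:=1-1/p\le\alpha<1 .
\]
Every such pair satisfies
\begin{equation}\label{lower}
u\ge c^{-1}d(\cdot,E)^\alpha .
\end{equation}
To see this, let $r=d(y,E)=|y-x|$ with $x\in E$. By \eqref{growth} there is $z\in B(x,r)$ with $u(z)\ge r^\alpha/c$ and $d(z,E)\ge r/c$. Since $s<n-1$, counting cubes in \eqref{reg} gives $w\in P\cap B(x,r)$ with $d(w,E)\ge r/c$. Join $y$ to $z$ by segments perpendicular and parallel to $P$, passing through $w$ if it is necessary to change sides. This can be done with length at most $cr$ and at distance at least $r/c$ from $E$. Harnack's inequality gives \eqref{lower}.

Take a point of $P\setminus E$, and blow up at a nearest point of $E$. After a rotation we obtain a balanced pair with
\[
0\in E\subset\Sigma:=\{x_n=0,\ x_1\le0\}.
\]
Write $x'=(x_1,x_n)$ and $d=d(x,\Sigma)\le|x'|$. By \cite{Kro,Aro} there is $h\in\cP(\Sigma,\R^n)$ which depends only on $x'$, is positive off $\Sigma$, and is homogeneous of degree $\lambda$. Euler's formula shows that $\nabla h\ne0$ off $\Sigma$. Homogeneity, radial comparison near the two faces of $\Sigma$, and \eqref{lower} give
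\begin{equation}\label{hu}
h\le c\,d\,|x'|^{\lambda-1},\qquad u\ge d^\alpha/c .
\end{equation}

Suppose first that $\alpha>\lambda$. By \eqref{hu}, $|x'|$ is bounded on $\{h>u\}$. This set is not empty, since $u\le cx_1^\alpha$ on the positive $x_1$ axis. So $M=\sup(h-u)$ is finite and positive. Along a maximizing sequence, $d$ stays away from $0$ and $u$ stays bounded; by \eqref{lower}, so does the distance to $E$. Translate parallel to $\{x'=0\}$ and pass to a limit. We get a balanced pair with $E\subset\Sigma$ for which $h-u$ attains its maximum $M$ off $\Sigma$. By Lemma \ref{standard} b), $h\equiv u+M$. This is impossible on $\Sigma$.

Now let $\alpha=\lambda$. Then $h/u\le c(d/|x'|)^{1-\lambda}$ off $\Sigma$. So $M=\sup h/u$ is finite and positive, and $d/|x'|$ stays away from $0$ along a maximizing sequence. Translate as before, and dilate so that $|x'|=1$. These operations leave $h$ unchanged. In the limit $h\le Mu$, with equality at a point off $\Sigma$, and so $h\equiv Mu$. By \eqref{lower}, $E=\Sigma$. This contradicts $s<n-1$, and Theorem \ref{border} is proved. \qed

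\section{Proof of Theorem \ref{corner}}\label{scorner}

Let $\sigma$ be the probability measure on $K$ giving mass $2^{-nk}$ to each cube of generation $k$. Distinct cubes of generation $k$ are at distance at least $(1-2b)\ell_k$. We use below that removing a closed totally disconnected set does not disconnect a domain in $\R^n$.

\begin{proposition}\label{nouniform}
Let $K$ be as in Theorem \ref{corner}. There is no $u\in\cP(K,O)$ with $K\subset O$ and $\mu_u=\sigma$.
\end{proposition}

\begin{proof}
Suppose $u$ exists. It is positive off $K$ in every component of $O$ that meets $K$. Let $z_0$ be the center of $[0,1]^n$, let $B_0=B(z_0,n)$, and let $G\in\cP(K,B_0)$ have boundary value $1$ on $\partial B_0$. By the comparison principle, $G$ is at most a constant multiple of $u$ near $K$. Lemma \ref{order} gives
\begin{equation}\label{dom}
\mu_G\le C\sigma\quad\text{for some }C<\infty.
\end{equation}

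We use a reflection inequality familiar from polarization \cite{BS}. Let $H$ be an open half space with $z_0\notin H$, and let $R$ be reflection in $\partial H$. Then
\begin{equation}\label{polar}
R(K\cap H)\subset K\quad\text{implies}\quad G\circ R\le G\ \text{ in }H\cap B_0 .
\end{equation}
Indeed $R(H\cap B_0)\subset B_0$, so $G\circ R$ is a subsolution in $H\cap B_0$, and the inequality holds on the boundary of $(H\cap B_0)\setminus K$.

Put $K_k=K\cap[0,\ell_k]^n$. We may take $H=\{x_i<\ell_k/2\}$ in \eqref{polar}. Lemma \ref{order}, applied near $K_k\cap H$, gives $\mu_G(RF)\le\mu_G(F)$ for Borel sets $F\subset K_k\cap H$. Doing this for each $i$, we see that $K_{k+1}$ has the largest $\mu_G$ measure among the $2^n$ children of $K_k$. So the positive sequence
\[
m_k=2^{nk}\mu_G(K_k)
\]
is nondecreasing. It is bounded by \eqref{dom}, and hence $m_{k+1}/m_k\to1$. It follows that each child of $K_k$ carries a fraction $2^{-n}+o(1)$ of $\mu_G(K_k)$.

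Let $g_k$ be the multiple of $G(\ell_k\,\cdot)$ whose measure gives mass $1$ to $[0,1]^n$. For $j\le k$ this measure gives mass at most $2^{nj}$ to $\ell_k^{-1}K_{k-j}$. So the $g_k$ are locally uniformly bounded, by Lemma \ref{supmu}. Along a subsequence $\ell_k^{-1}K\to E$ and $g_k\to g\in\cP(E,\R^n)$. The set $E\subset[0,\infty)^n$ is totally disconnected, and $g>0$ off $E$. The set $E\cap[0,1]^n$ is a corner Cantor set at positive distance from the rest of $E$.

From now on $R$ is reflection in $\{x_1=1/2\}$, and $F=E\cap[0,1]^n\cap\{x_1<1/2\}$. In the limit we have
\[
g\circ R\le g\ \text{ in }\{x_1<1/2\},\qquad\mu_g(F)=\mu_g(RF)=1/2 .
\]
Since $0\in F$, Lemma \ref{rigid} shows that
\begin{equation}\label{sym}
g=g\circ R\quad\text{near }0 .
\end{equation}

We continue this identity through $\Pi=\{x_2<0\}$. If $e$ has positive coordinates and $t\le0$, the half space $\{\langle x,e\rangle<t\}$ contains neither $z_0$ nor any point of $K$. So \eqref{polar} applies to it, and in the limit we get $\partial_eg\le0$ on $\{\langle x,e\rangle<0\}$. For $y\in\Pi$, the vectors $e$ with positive coordinates and $\langle y,e\rangle<0$ form a nonempty open set. Hence there are a unit vector $e$ and $\ep>0$ such that $-\partial_eg\ge\ep|\nabla g|$ near $y$.

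By Lemma \ref{cone}, the set $\{\nabla g=0\}$ is open and closed in $\Pi$. It is not all of $\Pi$, since $g>0$ there and $g(0)=0$. So it is empty, and $g$ is real analytic in $\Pi$. As $R\Pi=\Pi$, \eqref{sym} gives $g=g\circ R$ on $\bar\Pi$.

Finally, $K$ contains $(\ell_{k-1},0,\dots,0)$. So $E$ contains a point $x=(t,0,\dots,0)$ with $1/b\le t\le1/a$. Then $x\in\bar\Pi$ and $g(x)=0$, whereas $Rx$ has negative first coordinate and $g(Rx)>0$. This contradiction proves the proposition.
\end{proof}

We now prove Theorem \ref{corner}. Write $K\cap O$ as a countable union of pieces $K\cap Q$, where $Q$ is a cube of the construction whose concentric triple lies in $O$. Partition each piece by the cubes of later generations. If no cell is $N$-uniform, then the families $\cG_k$ of Lemma \ref{bourgain} have at most $C\theta^k2^{nNk}$ members. The lower limit in \eqref{dimK} is unchanged along an arithmetic progression. Therefore
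\[
\dim\mu_u\le\Big(1-\frac{\log(1/\theta)}{nN\log2}\Big)\dim K .
\]

So if the theorem is false, then for each $N$ there are a set $K$, a function $u$, and an $N$-uniform cell. Map the cube of this cell onto $[0,1]^n$ and normalize its mass to $1$. We obtain corner Cantor sets $K^N$ with ratios in $[a,b]$, and functions $u_N\in\cP(K^N,O')$, where $O'$ is the $(1-2b)$-neighborhood of the unit cube. Along a subsequence each ratio converges, and $K^N$ tends to a corner Cantor set $K$. By \eqref{unif}, $\mu_{u_N}$ tends weakly to the measure $\sigma$ of $K$. By Lemma \ref{supmu}, the $u_N$ are uniformly bounded in a fixed neighborhood of $K$ for large $N$. Lemma \ref{compact} now contradicts Proposition \ref{nouniform}. \qed

\section{Proof of Theorem \ref{line}}\label{sline}

Identify $\R^2$ with $\mathbb C$, and write $S_i(z)=r_iz+t_i$ with $r_i,t_i$ real. For a word $\mathbf i$, let $S_{\mathbf i}$ be the corresponding composition and $r_{\mathbf i}$ its ratio. Put $s=\dim K<1$, and let $\sigma$ be the probability measure on $K$ with $\sigma(S_{\mathbf i}K)=|r_{\mathbf i}|^s$. A function is \emph{even} if it is invariant under $z\mapsto\bar z$.

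For $p=2$, two solutions with the same measure differ by a function which is harmonic across $K$. The next lemma takes the place of this fact.

\begin{lemma}\label{cauchy}
Let $D_0$ be a disk centered at a point of $K$, and let $u_1,u_2\in\cP(K,D_0)$ be even. If $\mu_{u_1}=\mu_{u_2}=\sigma$ in $D_0$, then $u_1=u_2$.
\end{lemma}

\begin{proof}
Both functions are positive and nonconstant in the domain $D_0\setminus K$. Suppose $w=u_1-u_2\not\equiv0$. By Lemma \ref{standard} c), $w$ vanishes on no nonempty open set. Then $w$ takes both signs in every neighborhood of every $x\in K\cap D_0$. Otherwise Lemma \ref{rigid}, applied to a small piece $S_{\mathbf i}K$ containing $x$, would give $w=0$ near $x$.

Call a disk $D\Subset D_0$ centered on $K$ \emph{good} if $\partial D$ avoids $K$ and the critical points of $u_1$ and $u_2$. Since $K$ has zero length and the critical points are countable, almost every small radius is good. Write $D^+$ for the open upper half of $D$. We claim that
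\begin{equation}\label{finite}
\{w>0\}\cap D^+\ \text{ and }\ \{w<0\}\cap D^+\ \text{ have finitely many components}
\end{equation}
when $D$ is good. Since $w=0$ on $K$, the comparison principle shows that each component of $\{w\ne0\}\cap\bar D$ meets $\partial D$. On $\partial D$ the function $w$ is real analytic and not identically zero, so it has finitely many zeros. Thus $\{w\ne0\}\cap\bar D$ has finitely many components. As $w$ is even, folding along the real axis gives the same conclusion in $\overline{D^+}$. A connected relatively open subset of the convex set $\overline{D^+}$ has connected intersection with $D^+$. This proves \eqref{finite}.

Fix a good disk $D$, and let $x\in K\cap D$. Take good disks $D_k\subset D$, $k\ge1$, centered at $x$ and decreasing to $x$. Each set $\{w>0\}\cap D_k^+$ is nonempty and has finitely many components. By K\"onig's lemma we can choose a decreasing sequence of such components. Hence some path in $\{w>0\}\cap D^+$ converges to $x$. The same holds for $\{w<0\}$.

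The set $K\cap D$ is infinite. By \eqref{finite} there are components $W_\pm$ of $\{\pm w>0\}\cap D^+$, and points $x_1<x_2<x_3$ of $K\cap D$, such that each $x_i$ is the end of a path in $W_+$ and of a path in $W_-$. Let $\gamma_\pm$ be a simple arc from $x_1$ to $x_3$ whose interior lies in $W_\pm$. Let $J_\pm$ be the Jordan domain bounded by $\gamma_\pm\cup[x_1,x_3]$. It contains a small upper half disk about $x_2$.

Now $W_-$ is connected, accumulates at $x_2$, and misses $\partial J_+$. So $W_-\subset J_+$, and the highest point of $\gamma_-$ is strictly lower than that of $\gamma_+$. Interchanging the signs gives the opposite inequality, a contradiction.
\end{proof}

Let $B_0\supset K$ be a disk centered on the real axis, and let $G\in\cP(K,B_0)$ have boundary value $1$. Then $G$ is even. If $u\in\cP(K,O)$, then near each piece $S_{\mathbf i}K\subset O$ the function $u$ is at most a constant multiple of $G$. By Lemma \ref{order}, $\dim\mu_u\le\dim\mu_G$. So it suffices to derive a contradiction from $\dim\mu_G=s$.

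Let $\cD_k$ consist of the sets $S_{\mathbf i}K$, where $\mathbf i$ is a minimal word with $|r_{\mathbf i}|\le2^{-k}$. By \eqref{drop}, for each large $N$ there is an $N$-uniform cell $S_{\mathbf i_N}K$. Normalize $G\circ S_{\mathbf i_N}$ so that its measure gives mass $1$ to $K$. Since the sets $S_iK$ are disjoint, these functions belong to $\cP(K,O')$ for a fixed neighborhood $O'$ of $K$. By \eqref{unif} and Lemmas \ref{supmu} and \ref{compact}, a subsequence converges near $K$ to an even function $v$ of the same kind, with $\mu_v=\sigma$.

By \eqref{scale} and \eqref{alpha}, the even function $|r_{\mathbf i}|^{-\alpha}v\circ S_{\mathbf i}$ also has measure $\sigma$ near $K$. Lemma \ref{cauchy} gives, for every word $\mathbf i$,
\begin{equation}\label{funeq}
v\circ S_{\mathbf i}=|r_{\mathbf i}|^\alpha v\quad\text{in a neighborhood of }K .
\end{equation}
In particular $v\circ S_1=|r_1|^\alpha v$ in a disk about the fixed point $x_0$ of $S_1$. So the functions $|r_1|^{-k\alpha}v\circ S_1^k$ are eventually independent of $k$ on each compact set. Their limit $V$ is continuous in the plane, $p$-harmonic off the real axis, and satisfies $V\circ S_1=|r_1|^\alpha V$. By \eqref{funeq}, $V=v$ near $K$, and hence $V\circ S_2=|r_2|^\alpha V$ near $K$. By Lemma \ref{standard} c) the last identity holds in both half planes, and so everywhere.

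It follows that $V$ is invariant under $S_1S_2S_1^{-1}S_2^{-1}$. This map is translation by a real number $t$, and $t\ne0$ because $S_1$ and $S_2$ have different fixed points. Conjugating by $S_1^k$ shows that $V$ has the periods $r_1^kt$ for all $k$. Since $V(x_0)=0$, continuity gives $V=0$ on the real axis. But $V=v>0$ at points near $K$ which are not in $K$. This contradiction proves Theorem \ref{line}. \qed

\end{document}
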